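\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title{Near-Optimal Congestion for Integral Routing in Undirected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Congestion minimization asks for one path per demand pair so that the most heavily loaded edge is as light as possible. Randomized rounding has given the best published approximation ratio, $O(\log n/\log\log n)$, since 1987. In undirected graphs the known hardness is only $\Omega(\log\log n/\log\log\log n)$.

We close this gap up to lower-order factors. We show that every multicommodity flow with unit demands in an undirected graph can be rounded to paths, in randomized polynomial time, at a loss of $\log\log n\cdot(\log\log\log n)^{O(1)}$ in congestion. The approximation threshold of the problem is therefore $(\log\log n)^{1\pm o(1)}$, unless NP has randomized quasi-polynomial time algorithms.
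\end{abstract}

\section{Introduction}

Routing schemes for congestion are usually described by flows. Each source-target pair receives a unit flow, and the congestion is the largest total flow on an edge relative to its capacity. A connection that cannot be split must follow one path, and the standard way to choose it is to sample from the flow. Sampling can raise the congestion by a factor of $\Theta(\log n/\log\log n)$.

For oblivious schemes this loss is harmless, because their optimal competitive ratio is $\Theta(\log n)$ anyway. That ratio is attained by R\"acke's trees~\cite{Rae08}. It is also attained by the convex combination of electrical flows of Goranci, Henzinger, R\"acke, Sachdeva and Sricharan~\cite{GHRSS}, once that scheme is combined with the tight localization bound of~\cite{GNS}. When the demands are known in advance, a linear program finds the optimal flows, and the whole loss comes from rounding them. This is the \emph{congestion minimization} problem.

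The sampling algorithm of Raghavan and Thompson~\cite{RT} is optimal in directed graphs~\cite{CGKT}. In undirected graphs it is still the best published algorithm, but the strongest hardness result is $\Omega(\log\log n/\log\log\log n)$~\cite{AZ,ACGKTZ}. Closing this exponential gap is a central open problem in network routing (see~\cite{Chu12a,Chu14}).

\begin{center}
\emph{How much congestion must be lost when a flow in an undirected graph is rounded to paths?}
\end{center}

We show that the lower bound is essentially the right answer.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected graph with $n$ vertices and edge capacities at least $1$. Suppose that a list of unit demands has a fractional routing with congestion $\kappa$. There is a randomized algorithm, running in expected polynomial time, that routes every demand on a single path with congestion
\[
\max\{1,\kappa\}\cdot\log\log n\cdot(\log\log\log n)^{O(1)}.
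\]
\end{theorem}

This gives a $\log\log n\cdot(\log\log\log n)^{O(1)}$-approximation for congestion minimization with arbitrary capacities (Section~\ref{sec:cap}). By~\cite{ACGKTZ}, only the power of $\log\log\log n$ can be improved, unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\mathrm{polylog}\,n})$. We do not determine that power. The algorithm is necessarily not oblivious, but oblivious routing is one of its main tools: it certifies that the traffic we must repair is small.

\subsection*{Related work}

If all flow paths have length at most $L$, the Local Lemma rounds them with loss $O(\log L)$~\cite{LLRS}. The difficulty therefore lies in long paths. Chekuri, Shepherd and Weibel~\cite{CSW} bounded the integer flow-cut gap of series-parallel and $k$-outerplanar graphs.

In general graphs, congestion below the sampling bound was known when most of the demand may be discarded. Building on Rao and Zhou~\cite{RZ}, Andrews~\cite{And} routed a $1/\mathrm{polylog}\,n$ fraction of the optimum with congestion $\mathrm{poly}(\log\log n)$, and Chuzhoy~\cite{Chu12a} reduced the congestion to a constant. Chalermsook, Chuzhoy, Ene and Li~\cite{CCEL} routed a $1/\mathrm{polylog}\,n$ fraction of \emph{every} pair's demand with constant congestion. We use their theorem as a black box.

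We borrow several other ideas.
\begin{itemize}
\item Contracting well-linked clusters, and improving a clustering until few edges are cut, follows~\cite{Rae02,And,Chu12a,CCEL}.
\item The grouping of terminals along connected subgraphs is from~\cite{CKS}.
\item Our routers refine those in Chuzhoy's flow sparsifiers~\cite{Chu12b}. The decomposition behind them uses region growing~\cite{LR} and is related to flow-expander decompositions~\cite{BJS,Ana}.
\item Shortcutting long paths at a low rate also appears in low-step flow emulators~\cite{HHLRS}.
\item Our way of stopping loads from accumulating is a quantitative analogue of a dichotomy of Boja\'nczyk and Pilipczuk~\cite{BP}: a path can either be split in two or crosses a series of bridges.
\end{itemize}

\subsection*{Technical Overview}

Fix a large polylogarithmic threshold $w$. We refine a partition of the graph until all parts are single vertices, and route each demand when its terminals are separated.

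Suppose first that all sets of volume up to $w$ expand. Then we can attach highly connected \emph{hubs} and make every path visit one every $\mathrm{polylog}\,n$ steps. We sample the paths and delete each hub-to-hub piece that contains an edge of load more than $O(\log\log n)$. Only a $1/\mathrm{polylog}\,n$ fraction of the pieces is deleted. We prove that this holds on every cut of R\"acke's decomposition, so the gaps can be closed by~\cite{CCEL}. The required concentration comes from a shortcutting step that limits how often one path comes near one cut.

A general graph becomes expanding after we contract clusters with at most $w$ boundary edges. Recursing into these clusters is dangerous, since each level leaves traffic inside them. We therefore reduce the inherited traffic to a small number of single-commodity flows and spread these as evenly as possible. The edges on which spreading fails form a chain of tight cuts. We route the demands that cross this chain with a separate recursion of depth $O(\log w)$, after which the inherited load inside the new clusters is small again.

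To lose only one factor of $\log w=O(\log\log n)$, passing through a cluster must cost far less than the usual $\mathrm{polylog}\,w$. We prove a decomposition into clusters that route any boundary demand with congestion $O(\log\log w)$. All remaining losses come from instances of size $\exp(\mathrm{polylog}\,w)$. We solve those by applying the theorem to itself.

\section{Preliminaries}

Until Section~\ref{sec:cap}, $G=(V,E)$ is a connected graph with unit capacities and maximum degree $4$. Its number of vertices $n$ is large, and its demands have a fractional routing with congestion $1$. Auxiliary graphs are multigraphs with $n^{O(1)}$ unit-capacity edges. Bounds $\kappa,\mu$ on congestion are always at least $1$.

\subsection{Partitions and Clusters}

\paragraph*{Boundary} For a vertex set $A$, the set $\partial A$ consists of the edges with exactly one end in $A$, and $\vol(A)$ is the sum of the degrees in $A$. A demand between edges of $\partial A$ means a demand between their ends in $A$.

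\paragraph*{Partitions} An edge is \emph{exposed} by a partition $\cP$ if it joins two different parts. We write $H/\cP$ for the graph obtained by contracting the parts and deleting loops.

\paragraph*{Absorption} To \emph{absorb} a set $Y$ is to make it a part and delete its vertices from all other parts. If $|\partial Y|\le\tau$ and more than $\tau$ exposed edges lie inside $Y$, this lowers the number of exposed edges. Suppose that each part lies in a known set with at most $\tau$ boundary edges. Once no known set allows such a move, every part has at most $2\tau$ boundary edges.

\paragraph*{Parameters} Let $c_0$ be the absolute constant of Lemma~\ref{lem:expanding}, and set
\[
\delta=1/(2c_0),\qquad w=\lceil\log^{10c_0}n\rceil,\qquad N=\exp(\log^3w).
\]
\emph{Few} means at most $w^{O(1)}$. The exponents are absolute constants and do not grow with the depth of any recursion. Lemma~\ref{lem:decomp} fixes a parameter $D=O(\log\log w)$.

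Let $\Psi$, with $D\le\Psi\le\log^{O(1)}w$, be such that on graphs with at most $N$ edges we can efficiently round fractional congestion $\kappa$ to integral congestion $\Psi\kappa$. We write $X\lesssim Y$ for $X\le\Psi^{O(1)}Y$. All congestion bounds in our algorithm are $\log^{O(1)}w$.

\paragraph*{Clusters} A \emph{cluster} is a connected set $U$ with the following property. Every fractional demand between edges of $\partial U$, with total at most $1$ at each edge, can be routed inside $U$ with congestion $D$. Single vertices are clusters. The demands of $G$ with both terminals in a cluster can be fractionally routed inside it with congestion $D+1$, by replacing their excursions.

\subsection{Known Results}

We freely use the integrality of single-commodity flows, and the following facts.

\begin{fact}[Rounding]\label{f:round}
Fractional congestion $\kappa$ can be rounded to $O(\kappa+\log m)$ in a graph with $m$ edges~\cite{RT}. If all flow paths have at most $L$ edges, it can be rounded to $O(\kappa+\log L+\log\log n)$.
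\end{fact}

For the second claim, sample $W=\lceil\log n\rceil$ paths per demand, so that each edge lies on $O(\kappa W)$ of them. Then choose one path per demand uniformly. The load of an edge depends on $O(\kappa W^2L)$ other loads, so the algorithmic Local Lemma~\cite{MT} applies.

\begin{fact}[Expanders~\cite{LR}]\label{f:exp}
For $\eta\in(0,1)$, we can partition any graph into sets inducing subgraphs of conductance $\Omega(\eta/\log^2n)$, exposing at most an $\eta$ fraction of the edges. In a graph of conductance $\phi$, every demand with total at most $\deg(v)$ at each vertex $v$ has a fractional routing with congestion and path lengths $(\phi^{-1}\log n)^{O(1)}$.
\end{fact}

\begin{fact}[Oblivious routing~\cite{Rae02,HHR}]\label{f:tree}
For a connected graph we can compute a laminar family $\cT$ of vertex sets, of depth $h=O(\log n)$, with the following property. If each $S\in\cT$ separates at most $\epsilon|\partial S|$ units of a demand, then the demand can be fractionally routed with congestion $\epsilon q$, where $q=\log^3n$.
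\end{fact}

\begin{fact}[Routing with slack~\cite{CCEL}]\label{f:slack}
There is a constant $c_1$ such that unit demands with fractional congestion at most $1/\log^{c_1}n$ can all be routed integrally with congestion $O(1)$, in randomized polynomial time.
\end{fact}

This is the integral concurrent flow theorem. If demands $d(s,t)$ are fractionally routable, it finds $\lfloor d(s,t)/\mathrm{polylog}\,n\rfloor$ paths for every pair with constant congestion.

\begin{fact}[Grid minors~\cite{CC,FHL}]\label{f:grid}
Given a graph and an integer $g$, we can find in randomized polynomial time either a $g\times g$ grid minor or a tree decomposition of width $g^{O(1)}$.
\end{fact}

\begin{fact}[Grouping, see~\cite{CKS}]\label{f:group}
The edges of a connected graph with at least $g$ edges can be partitioned into connected subgraphs with between $g$ and $3g$ edges each.
\end{fact}

\section{Algorithm for routing}

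A \emph{refinement} of a cluster $U$ of $G$ is a partition of $U$ into clusters, together with paths in $G[U]$ for all demands whose terminals lie in two different parts. Its \emph{cost} is the congestion of these paths.

Let $T\ge2$. A cluster $U$ is a \emph{$T$-router} if the following holds. Take any $k$ pairs of edges of $\partial U$ in which each edge occurs at most $\mu\le w$ times. We can split the pairs into at most $T$ groups and give each group an integral flow in $G[U]$ of congestion $O(D\mu)$. This flow moves the ends of the group's pairs to certain target vertices. However the ends are matched to the targets of their group, the resulting \emph{residual pairs} satisfy one of two conditions:
\begin{itemize}
\item[(R1)] They can be routed integrally in $G[U]$ with congestion $2$.
\item[(R2)] Each group has at most $\lceil k/T\rceil$ pairs, and the groups can be fractionally routed in disjoint subgraphs of $G[U]$ with congestion $O(D(\mu/T+1))$.
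\end{itemize}

The algorithm starts with the partition $\{V\}$. While some part $S$ has more than one vertex, it runs the following phase. The parameters $T$ and $\sigma$ are chosen in the proof of Lemma~\ref{lem:phase}.

\paragraph*{Algorithm \textsc{Phase}$(S)$}
\begin{enumerate}
\item Make each terminal in $S$ of an already routed demand a singleton part. Partition the rest of $S$ into $T$-routers (Lemma~\ref{lem:routers}). Route the demands that this separates.
\item In each router, erase the maximal subpaths of the paths that existed before the phase, and apply the router property to their pairs of ends. Let $f_j$ be the sum over all routers of the flows of group $j$.
\item For $j=1,\dots,T$, do the following in each current part $U\subseteq S$. Spread the restriction of $f_j$ to $G[U]$ and refine $U$ (Lemma~\ref{lem:spread}). Then refine each resulting part with more than one vertex (Lemma~\ref{lem:refine}).
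\item Decompose the flows into paths and route the residual pairs. Use these routes to replace the erased subpaths, and shortcut all walks to paths.
\end{enumerate}

\section{Proof of correctness}

The analysis rests on the following lemmas, all of which are algorithmic. We prove them in Sections~\ref{sec:decomp} to~\ref{sec:spread}.

\begin{lemma}[Decomposition]\label{lem:decomp}
In any multigraph, a set $A$ with $|\partial A|\le N$ can be partitioned into clusters $P$ with $\sum_P|\partial P|^{1+\delta}\le|\partial A|^{1+\delta}$. In particular, $|\partial P|\le|\partial A|$ for each $P$, and $\sum_P|\partial P|\le|\partial A|^{1+\delta}$.
\end{lemma}

\begin{lemma}[Routers]\label{lem:routers}
Let $2\le T\le w$. In a subgraph of $G$, a set $A$ with few boundary edges can be partitioned into $T$-routers with at most $|\partial A|$ boundary edges each, exposing at most $N/2$ edges.
\end{lemma}

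\begin{lemma}[Few demands]\label{lem:few}
In a subgraph of $G$, few demands with fractional congestion $\kappa\le\sqrt w$ can be routed integrally with congestion $\lesssim\kappa+\log w$.
\end{lemma}

\begin{lemma}[Expanding refinement]\label{lem:refine}
Every cluster of $G$ with few boundary edges and more than one vertex has a refinement of cost $\lesssim\log w$. It has at least two parts, each with at most $w$ boundary edges.
\end{lemma}

\begin{lemma}[Spreading]\label{lem:spread}
Let $U$ be a cluster of $G$ with few boundary edges, and let $\sigma\ge1$ and $2\le\rho\lesssim1$ be integers. Let $f$ be an integral flow in $G[U]$ of congestion at most $\rho\sigma$ that is conserved at all but few vertices. Then there are:
\begin{itemize}
\item a refinement of $U$ of cost $\lesssim\log w$ whose parts have few boundary edges, and
\item an integral flow $f'$ with the same net flow as $f$ at every vertex, which has congestion at most $\rho\sigma$ overall and at most $\sigma$ on edges inside parts.
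\end{itemize}
\end{lemma}

We first record how to pass through contracted clusters.

\begin{lemma}[Lifting]\label{lem:lift}
Let $\cP$ partition a cluster $U$ of $G$ into clusters with few boundary edges. The demands inside $U$ that $\cP$ separates have fractional congestion $O(D)$ in $G[U]/\cP$. An integral routing of them in $G[U]/\cP$ with congestion $\mu\le\log^{O(1)}w$ yields a refinement of cost $\lesssim\mu+\log w$.
\end{lemma}
\begin{proof}
The first claim holds because $U$ is a cluster. Inside a part $P$ we must connect pairs of boundary edges, and connect terminals of separated demands to prescribed boundary edges. These terminals reach $\partial P$ with congestion $1$ along their fractional flows. So we have $O(\mu|\partial P|)$ pairs with fractional congestion $O(D\mu)$ in $G[P]$. Apply Lemma~\ref{lem:few}.
\end{proof}

\begin{lemma}\label{lem:phase}
The algorithm routes all demands of $G$ with congestion $\lesssim\log w$.
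\end{lemma}
\begin{proof}
We maintain the following invariant between phases, for a suitable $\lambda\lesssim\log w$. All parts are clusters with at most $w$ boundary edges, all separated demands are routed, and every edge inside a part has load at most $\lambda$.

Consider a phase on $S$. A routed demand with a terminal in $S$ has its other terminal outside $S$, so there are at most $w$ such terminals. Step 1 therefore applies Lemma~\ref{lem:routers} to a set with at most $5w$ boundary edges. The contracted graph has at most $N$ edges, so the definition of $\Psi$ and Lemma~\ref{lem:lift} give a refinement of cost $\lesssim\log w$.

In Step 2 we ignore subpaths without edges. Every other subpath joins two ends of boundary edges of its router, and at most $4\lambda$ subpaths end at any vertex. So the router property applies with $\mu=4\lambda$, and each $f_j$ has congestion at most $C_1D\lambda$ for a constant $C_1$. By (R1), or by (R2) and Lemma~\ref{lem:few}, the residual pairs can be routed with congestion at most $C_2(\lambda/T+\log w)$. Here $C_2\lesssim1$ depends on neither $T$ nor $\lambda$.

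Set $T=\lceil4C_2\rceil$ and $\rho=\lceil8C_1DT\rceil$. An edge is affected by at most $2T+1$ refinements during the phase. Their total cost is at most some $C_3\lesssim\log w$ that does not depend on $\lambda$. Set
\[
\lambda=4\lceil C_3+C_2\log w+T\rceil,\qquad \sigma=\lfloor\lambda/(4T)\rfloor .
\]
Then $C_1D\lambda\le\rho\sigma$. The restriction of $f_j$ to a part is conserved except at ends, targets and boundary vertices, so Lemma~\ref{lem:spread} applies. Spreading preserves net flows, so the router property still holds in Step 4.

An edge inside a final part was inside a part after each spreading step. Its load is thus at most
\[
T\sigma+C_2(\lambda/T+\log w)+C_3\le\lambda .
\]
Lemma~\ref{lem:refine} restores the bound $w$ on boundaries and ensures that $S$ is split. This proves the invariant. An edge exposed during the phase has load at most $T\rho\sigma+2\lambda\lesssim\log w$, and later phases never increase that load.
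\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Section~\ref{sec:cap} reduces the theorem to our setting, and Lemma~\ref{lem:phase} gives congestion $\Psi^{O(1)}\log\log n$. By Fact~\ref{f:round} we may take $\Psi=O(\log^3w)$. This proves the theorem, for all graphs, with the weaker factor $(\log\log n)^{O(1)}$. Applied to graphs with at most $N$ edges, that weaker theorem allows $\Psi=(\log\log N)^{O(1)}=(\log\log\log n)^{O(1)}$. A second application of Lemma~\ref{lem:phase} completes the proof.
\end{proof}

\subsection{Decomposition into Clusters}\label{sec:decomp}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Splitting a set into its components does not increase $\sum_P|\partial P|^{1+\delta}$. It suffices to show that a connected set $S$ with $b=|\partial S|\le N$ is either a cluster or can be split without increasing this sum.

Let every ordered pair of edges of $\partial S$ have demand $1/b$. If this is routable in $S$ with congestion $D$, then $S$ is a cluster, by routing through a uniformly random boundary edge. Otherwise, LP duality gives lengths on the edges inside $S$, of total length at most $b$, under which two random boundary edges have average distance more than $D$.

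\emph{Case 1: a ball $B$ of radius $D/4$ contains the ends of at least $2b/3$ boundary edges.} The average distance from a boundary edge to $B$ is at least $D/4$. Averaging over thresholds for the distance from $B$, we find a set that contains $a$ boundary edges, with $0<a\le b/3$, and has $c\le4a/D$ edges to the rest of $S$. For $D$ larger than a constant depending on $\delta$,
\[
(a+c)^{1+\delta}+(b-a+c)^{1+\delta}\le\bigl(2^{-\delta}(a+c)+b-a+c\bigr)b^\delta\le b^{1+\delta}.
\]

\emph{Case 2: there is no such ball.} Fix a constant $\eta\le1/36$ with $(1+6\eta)(3/4)^\delta<1$, and a parameter $R=(\log N)^{O(1)}$ chosen below. Take $D\ge8+4\ln(2R)/\eta$, which allows $D=O(\log\log w)$.

We remove balls from a set $X$, initially $S$. For a center $v$ and distances within $X$, let $m_v(t)$ be the number of edges of $\partial X$ that end within distance $t$, plus the total length of edges and portions of edges within distance $t$. Let $c_v(t)$ be the number of edges from this ball to the rest of $X$. Then $m_v$ grows at rate at least $c_v$. The total mass of $X$, meaning $|\partial X|$ plus the length inside $X$, starts at most $2b$.

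While some $v$ has $m_v(2)\ge b/R$, choose a radius $2\le t\le2+\ln(2R)/\eta$ with $c_v(t)\le\eta m_v(t)$ and remove that ball. Such a radius exists, as otherwise $m_v$ would exceed $2b$. The total mass falls by at least $(1-\eta)m_v(t)$, so at most $3\eta b$ edges are cut altogether. Each removed ball has at most $2b/3+3\eta b\le3b/4$ boundary edges, and their boundaries sum to at most $(1+6\eta)b$.

Now every $v\in X$ has $m_v(2)<b/R$. Hence some radius in $[1,2]$ gives a ball around $v$ with at most $\tau=2b/R$ boundary edges. Partition $X$ into balls of radius at most $1$ by region growing. A ball of radius $1/2$ is either a whole component or contains length at least $1/2$, so at most $2b\ln(2b)$ edges are exposed. Each part lies in a known set with at most $\tau$ boundary edges. After absorption, every part has at most $2\tau$ boundary edges, and no more edges are exposed than before.

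Summing over all parts gives
\[
\sum_P|\partial P|^{1+\delta}\le\Bigl((1+6\eta)(3/4)^\delta+(2+4\ln 2b)(4/R)^\delta\Bigr)b^{1+\delta}.
\]
For a suitable $R=(\log N)^{O(1)}$ this is less than $b^{1+\delta}$, so the split is also nontrivial.
\end{proof}

\subsection{Routing Few Demands}

\begin{proof}[Proof of Lemma~\ref{lem:routers}]
Let $U$ be a cluster with $b$ boundary edges, where $b$ is few. We show that $U$ is a $T$-router, or can be partitioned into sets with at most $b/2$ boundary edges while exposing few edges. Alternating this with Lemma~\ref{lem:decomp} gives a recursion of depth $O(\log w)$. It exposes $w^{O(\log w)}\le N/2$ edges.

If $b<20$, move all ends to a single vertex. Otherwise let $\tau=\lfloor b/4\rfloor$. We maintain a partition of $U$ into connected parts, each inside a known set with at most $\tau$ boundary edges. We start with singletons, absorb known sets whenever that helps, and split parts into components. So all parts have at most $b/2$ boundary edges.

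Let $H$ be the contracted graph. If $H$ has at most $N_1$ edges, for a large enough $N_1=w^{O(1)}$, we are done. Otherwise we either show that $U$ is a router or find a new set to absorb. Apply Fact~\ref{f:grid} to $H$ with $g=wb$.

\emph{Case 1: a grid minor.} Its rows and columns give connected subgraphs of $G[U]$. The rows are disjoint, the columns are disjoint, and every row meets every column. Choose a vertex $z_r$ in each row, and compute a maximum flow from $\partial U$ to these vertices, each of which may receive one unit.

If the value is less than $\tau$, there is a set $Y\subseteq U$ with $|\partial Y|+|\{r:z_r\notin Y\}|<\tau$. Then $Y$ contains an entire row, and so more than $\tau$ exposed edges. Absorb it.

Otherwise $\tau$ edges of $\partial U$ are linked to distinct rows by edge-disjoint paths. Given pairs with $2k\le\mu b\le g$ ends, use the cluster property to move the ends evenly to those edges, and follow the paths. Then send each end through a column of its own to the vertex $z_r$ of a row of its own. This flow has congestion $O(D\mu)$. Any pairing of the targets can be routed with congestion $2$, using one column per pair. So (R1) holds.

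\emph{Case 2: a tree decomposition of width $g^{O(1)}$.} Remove $O(T)$ bags so that each remaining component of $H$ has at most $|E(H)|/(8T)$ edges. Degrees in $H$ are at most $b/2$, so this removes few edges, with a bound independent of $N_1$. Combine the components into $T$ disjoint sets, each containing at least $|E(H)|/(8T)$ edges of $H$, and decompose each set in $G$ by Lemma~\ref{lem:decomp}. For large $N_1$, the $j$-th set contains a cluster $P_j$ with more than $\tau$ exposed edges inside it.

If some $Y$ with $P_j\subseteq Y\subseteq U$ has $|\partial Y|\le\tau$, absorb it. Otherwise, for every $j$ there are $\tau$ edge-disjoint paths from $\partial U$ to distinct edges of $\partial P_j$. Split the pairs evenly into $T$ groups. Move the ends of group $j$ evenly to the starts of these paths, and follow the paths to $P_j$. This flow has congestion $O(D\mu)$, and each edge of $\partial P_j$ receives $O(\mu/T+1)$ ends. The $P_j$ are disjoint clusters, so (R2) holds.
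\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Let there be $k\ge2$ demands. Make their terminals singletons and partition the other vertices into $T$-routers, where $T=\lceil CD\Psi\rceil$ for a large constant $C$. Route the demands on simple paths in the contracted graph with congestion $\mu=\Psi\kappa$. Each router is crossed by at most $k$ paths.

The flows given by the router property have total congestion $O(TD\mu)\lesssim\kappa$. Under (R1) we finish with congestion $2$. Under (R2) we recurse on disjoint subgraphs, each with at most $\lceil k/T\rceil$ demands and fractional congestion at most $\kappa/2+O(D)$. The recursion has depth $O(\log w)$. The fractional congestions along any branch therefore sum to $O(\kappa+D\log w)$.
\end{proof}

\subsection{Routing in Expanding Graphs}

We begin with the repair argument. Let $\Gamma$ be a connected graph with some vertices designated as \emph{hubs}. A \emph{piece} is a path of at most $L$ edges between two distinct hubs. An \emph{option} for a demand between two hubs is a sequence of pieces leading from one to the other.

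\begin{lemma}\label{lem:repair}
Suppose that each demand has $W$ options, and that each edge lies on at most $\Delta$ pieces, counted over all demands and options. There is $K=(L\Delta\log n)^{O(1)}$ such that, if every two hubs are $K$-edge-connected, the demands can be routed with congestion $O(\Delta/W+\log(L\Delta\log n))$.
\end{lemma}
\begin{proof}
Take $\cT$ from Fact~\ref{f:tree} and let $\epsilon=1/(q\log^{c_1}n)$. A piece \emph{crosses} $S\in\cT$ if it uses an edge of $\partial S$. It is \emph{near} $S$ if it shares an edge with a piece that crosses $S$, possibly itself. At most $\Delta|\partial S|$ pieces cross $S$, and at most $L\Delta^2|\partial S|$ are near $S$. Each piece is near at most $2hL^2\Delta$ sets.

We need the following observation:
\begin{quote}
$(*)$ If pieces $p,p'$ are both near $S$, and $S'\in\cT$ separates an end of $p$ from an end of $p'$, then $p$ or $p'$ is near $S'$.
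\end{quote}
To see this, let $r,r'$ be pieces that cross $S$ and share an edge with $p,p'$ respectively. If neither $p$ nor $p'$ is near $S'$, then none of the four pieces crosses $S'$. So one of $r,r'$ lies inside $S'$ and the other lies outside. Both contain vertices in $S$ and vertices outside $S$, which contradicts laminarity.

\emph{Shortcutting.} Let $R=\lceil16hL^3\Delta^3/\epsilon\rceil$. Each demand independently picks a uniformly random option and goes through the sets $S\in\cT$ in a fixed order. If more than $2R$ of its surviving pieces are near $S$, it \emph{marks} a uniformly random one among the first $R$ and one among the last $R$. It then deletes all pieces strictly between the two.

In the end, each demand has at most $2R$ surviving pieces near any set. Each piece is marked with probability at most $2hL^2\Delta/R$. Every gap lies between two marked surviving pieces that are near a common set, as one sees from the last deletion in that gap.

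\emph{Dropping.} Let $C=\lceil6\Delta/W+\log_2(4L\Delta/\epsilon)\rceil$. An edge is \emph{overloaded} if more than $C$ demands have a surviving piece through it. By the Chernoff bound, this has probability at most $2^{-C}$. Drop all surviving pieces that contain an overloaded edge. For each gap and each dropped piece, create a \emph{request} between its two ends. The kept pieces have congestion at most $C$, and together with the requests they connect all demands.

By $(*)$, the number of requests separated by $S$ is at most
\[
Z_S=2\cdot\#\{\text{marked surviving pieces near }S\}+\#\{\text{pieces crossing }S\text{ with an overloaded edge}\}.
\]
The choices of $R$ and $C$ give $\mathbb E Z_S\le\epsilon|\partial S|/2$.

Only the at most $L\Delta^2|\partial S|$ demands with a piece near $S$ affect $Z_S$. Changing the outcome for one demand changes the first term by at most $4R$. It changes the status of at most $4RL$ edges on pieces crossing $S$, and hence the second term by at most $4RL\Delta$. McDiarmid's inequality gives
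\[
\Pr\bigl[Z_S>\epsilon|\partial S|\bigr]\le\exp\Bigl(-\frac{\epsilon^2|\partial S|}{128R^2L^3\Delta^4}\Bigr).
\]
A set that separates a request separates two hubs, so it has $|\partial S|\ge K$. For a suitable $K$, a union bound shows that with high probability every $S\in\cT$ separates at most $\epsilon|\partial S|$ requests. By Facts~\ref{f:tree} and~\ref{f:slack}, the requests can then be routed with congestion $O(1)$.
\end{proof}

For a vertex set $A$ of a graph $H$, let $\nu(A)=\min\{\vol(A),\vol(\bar A),w\}$. Call $H$ \emph{$\beta$-expanding} if $|\partial A|\ge\beta\nu(A)$ for all $A$.

\begin{lemma}\label{lem:expanding}
There is an absolute constant $c_0$ with the following property. If $H$ is connected and $\beta$-expanding, and $w\ge(\beta^{-1}\log n)^{c_0}$, then fractional congestion $\kappa\le\log n$ in $H$ can be rounded to $O(\kappa+\log w)$.
\end{lemma}
\begin{proof}
Write $z=\beta^{-1}\log n$. We choose $g,L_0,K=z^{O(1)}$ in this order, with $g\ge1/\beta$ and with exponents that do not depend on $c_0$. Let $M=9Kg$, and take $c_0$ so large that $w\ge4M$. If $H$ has fewer than $4M$ edges, use Fact~\ref{f:round}.

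\emph{Packing expanders.} We pack edge-disjoint subgraphs of conductance $\Omega(\beta/\log^2n)$, each with at least $M$ edges. Let $\vol_1(A)$ be the volume of $A$ in the packed edges. We continue until
\begin{equation}\label{eq:pack}
|\partial A|+\vol_1(A)\ge\tfrac\beta4\vol(A)\qquad\text{for all }A,
\end{equation}
which can be tested by a minimum cut computation.

If $A$ violates~\eqref{eq:pack}, apply Fact~\ref{f:exp} with $\eta=\beta/4$ to the unpacked edges inside $A$. By averaging, some resulting set $P$ has all but a $\beta/2$ fraction of its volume on unpacked edges inside $P$. If there were fewer than $M$ such edges, then $\vol(P)<4M$ and $|\partial P|\le\beta\vol(P)/2$, contradicting expansion. So these edges can be added to the packing.

\emph{Hubs.} Split each packed subgraph $Y$ into groups by Fact~\ref{f:group}. Add a new hub for $Y$, and join it to one vertex of each group by a \emph{port} edge. The resulting graph $\Gamma$ has three properties.

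(i) \emph{Every two hubs are $K$-edge-connected.} Each hub has at least $3K$ groups. If a cut of fewer than $K$ edges separated two hubs, each side would contain $2K$ entire groups. The cut would then have at least $\beta\min\{2Kg,w\}\ge K$ edges of $H$, a contradiction.

(ii) \emph{Each vertex $v$ of $H$ has a distribution over paths to hubs, called tendrils, of length at most $L_0$. If every $v$ sends $\deg_\Gamma(v)$ units along its distribution, the congestion is at most $L_0$.} Add to $H$ a root, joined to each $v$ by one edge per packed edge at $v$. By~\eqref{eq:pack}, this graph has conductance $\Omega(\beta)$, and the root has degree at least $\beta\vol(H)/4$. By Fact~\ref{f:exp}, every $v$ can send $2\deg_H(v)\ge\deg_\Gamma(v)$ units to the root with congestion and length $z^{O(1)}$. Replace each root edge by a path through the group of its packed edge to the port.

(iii) \emph{Pairs of ports of a common hub, with each port in at most $\mu$ pairs, can be routed integrally in $H$ with congestion $O(\mu+\log w)$.} Spread each end uniformly over the edges of its group. The demand at $v$ is then at most $\mu\deg_Y(v)/g$. For large $g$, Fact~\ref{f:exp} routes it in $Y$ with congestion $\mu$ and length $z^{O(1)}$. Apply Fact~\ref{f:round}.

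\emph{Moving terminals to hubs.} Demands with at least half their flow on paths of length at most $L_0$ are routed by Fact~\ref{f:round}. For the others, keep only the longer paths and rescale. From each terminal, follow the flow to the start of a uniformly random one of the first $L_0$ edges, and then follow a tendril. By (ii), this sends all terminals to hubs with congestion $O(\kappa)$, so an integral flow does the same. We obtain demands between hubs with fractional congestion $O(\kappa)$ in $\Gamma$.

\emph{Options.} Sample $W=\lceil\log n\rceil$ simple paths for each of these demands, so that each edge lies on $O(\kappa W)$ paths. Cut each path into segments of $L_0$ edges and a shorter remainder. For each full segment, independently choose a uniformly random edge and a random tendril from its start. The tendril is empty if that vertex is a hub. By (ii) and the Chernoff bound, each edge lies on $O(\kappa W)$ tendrils with high probability.

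Walking out and back along the tendrils turns each path into an option, with $L=4L_0$ and $\Delta=O(\kappa W)$. Choose $K$ as required by Lemma~\ref{lem:repair}. That lemma routes the demands in $\Gamma$ with congestion $O(\kappa+\log w)$. Finally, use (iii) to replace all passages through hubs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:refine}]
Let $S$ be the cluster and $\beta_0=w^{-\delta}/(10D)$. Start with the partition $\cP$ into singletons. Let $H=G[S]/\cP$, and compute the family $\cT$ for $H$.

Suppose that some $A\in\cT$ has $|\partial_HA|<\beta_0\nu(A)$. Replacing $A$ by its complement if necessary, assume that at most half of the edges of $\partial S$ end in $A$. Since $S$ is a cluster,
\[
|\partial_GA|\le(1+D)|\partial_HA|\le w^{-\delta}\nu(A)/5\le w .
\]
Repartition $A$ by Lemma~\ref{lem:decomp}. The number of exposed edges inside $A$ falls from at least $(1-\beta_0)\vol_H(A)/2$ to at most $\vol_H(A)/10$. There are still at least two parts, each with at most $w$ boundary edges. Repeat this while possible.

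We claim that the final $H$ is $(\beta_0/q)$-expanding. Fix a set $A$. By Fact~\ref{f:tree} and max-flow min-cut in the tree of $\cT$, some subfamily $\cT'$ separates every vertex of $A$ from every vertex of $\bar A$ and has $\sum_{B\in\cT'}|\partial_HB|\le q|\partial_HA|$. The sides of smaller volume of these cuts together cover $A$ or $\bar A$. Hence
\[
\nu(A)\le\sum_{B\in\cT'}\nu(B)\le q|\partial_HA|/\beta_0 .
\]
Since $\beta_0/q\ge w^{-\delta}/\log^4n$, our choice of $w$ and $\delta$ satisfies the hypothesis of Lemma~\ref{lem:expanding}. That lemma and Lemma~\ref{lem:lift} give cost $\lesssim\log w$.
\end{proof}

\subsection{Spreading a Flow}\label{sec:spread}

A \emph{chain} is a connected directed multigraph whose vertices have integer levels, such that every arc stays within a level or goes up one level. It may have \emph{dangling} arcs, which have only one end in the graph and count as boundary edges. In-degree equals out-degree at every vertex. There are few dangling arcs, and few arcs are incident to any one level. Routings ignore directions and do not use dangling arcs.

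The arcs incident to a set $U$ decompose into closed trails, each within one level, and $|\partial U|/2$ \emph{lanes}, each running from an entering arc to a leaving arc. The \emph{width} of $U$ is the largest number of arcs inside $U$ between two consecutive levels. It is at most $|\partial U|/2$ and cannot increase when passing to a subset. A set is \emph{flat} if it lies in one level. It is a \emph{pipe} if all its lanes enter at its lowest level and leave from its highest.

Scan the levels of a pipe with $k$ lanes upwards. Close a \emph{window} as soon as one connected component of the levels scanned since the last window contains more than $0.99k$ lanes. We use three properties.

\begin{itemize}
\item[(P1)] A set with few boundary arcs and width at most $k$ splits into few flat sets and few pipes with at most $k$ lanes. Indeed, separate the levels at which its boundary arcs end. The slices between them are pipes.
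\item[(P2)] A window, or the unfinished rest of the pipe, splits into its top level and at most $k$ pipes with at most $0.99k$ lanes. These pipes are the components below the top level.
\item[(P3)] Given $k$ consecutive windows, there are at least $0.95k$ \emph{good} lanes with the following property. Pairs of vertices on good lanes, with at most $\mu$ ends on each lane, can be routed integrally with congestion $O(\mu)$.
\end{itemize}

For (P3), call a lane good if it lies in the large component of at least $0.8k$ of the windows. Markov's inequality gives the count. Two good lanes share at least $0.6k$ large components, and there are at most $\mu k/2$ pairs. So we can greedily assign each pair a shared component, using each component $O(\mu)$ times. The pair follows its two lanes and a simple path in that component.

In a chain, we can remove the additive term from Lemma~\ref{lem:few}.

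\begin{lemma}\label{lem:fewchain}
In a chain, few demands with fractional congestion $\kappa$ can be routed integrally with congestion $\lesssim\kappa$.
\end{lemma}
\begin{proof}
Let $U$ be a cluster with $b$ boundary arcs, where $b$ is few, and fix its lanes. Split $U$ by (P1). While some pipe has $k\ge b/4$ lanes and fewer than $k$ windows, split it by (P2). Pipes start with at most $b/2$ lanes, so $O(1)$ rounds suffice.

Suppose that we meet a pipe with $k\ge b/4$ lanes and at least $k$ windows. Its good lanes are portions of $\Omega(b)$ distinct lanes of $U$. Consider any pairs of edges of $\partial U$ with each edge in at most $\mu$ pairs. By the cluster property, an integral flow of congestion $O(D\mu)$ moves their ends evenly to the starts of those lanes. We follow the lanes to the pipe and apply (P3). So $U$ routes all such pairs integrally with congestion $O(D\mu)$. Call such a cluster \emph{finished}, and call singletons finished too.

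Otherwise we split the flat sets into singletons. We have then partitioned $U$ into singletons and sets with fewer than $b/2$ boundary arcs, exposing few arcs.

Now make all terminals singletons. On the remaining vertices, alternate Lemma~\ref{lem:decomp} with the procedure above. After $O(\log w)$ levels all parts are finished, and at most $N$ arcs are exposed. Route in the contracted graph with congestion $\Psi\kappa$, and then inside the parts.
\end{proof}

\begin{lemma}\label{lem:chain}
In a chain, any demands with fractional congestion $\kappa\le w$ can be routed integrally with congestion $\lesssim\kappa\log w$.
\end{lemma}
\begin{proof}
Fix the fractional routing. A set \emph{holds} a demand if more than half of the demand's flow is on paths inside the set. The demands held by $X$ have fractional congestion at most $2\kappa$ inside $X$. We build a laminar family, and route each demand inside the smallest member that holds it.

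Two situations are easy. A flat set holds few demands. Also, if $X$ is partitioned into few sets with few boundary arcs, then few demands are held by $X$ and by no part, since each sends half its flow over those arcs. In both cases Lemma~\ref{lem:fewchain}, applied to the components of the set, routes these demands with congestion $\lesssim\kappa$.

We first split the chain by (P1). It then suffices to partition a pipe $U$ with $k$ lanes into flat sets and pipes with at most $0.99k$ lanes, and to route the demands held by $U$ and by no part with congestion $\lesssim\kappa$. The recursion has depth $O(\log w)$.

If $U$ has fewer than $2k$ windows, (P2) gives few parts and we are done. Otherwise divide $U$ into \emph{segments} of $k$ windows, appending what is left over to the last segment. Apply (P3) to the first $k$ windows of each segment. An arc between consecutive segments is a \emph{gate} if its lane is good in both. Between two consecutive segments there are at least $0.9k$ gates and at most $0.1k$ other arcs. Cut each gate into two dangling halves, and write $\partial'$ for boundaries in the resulting graph.

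\emph{An intermediate partition.} Start with the segments as parts, and let $F$ be the set of exposed arcs other than gates. Suppose that some $A\subseteq U$ has more than $2|\partial'A|$ arcs of $F$ inside it. Such a set can be found by a minimum cut computation.

Greedily combine consecutive segments into maximal blocks, so that each block is a single segment or contains the ends of at most $k$ arcs of $\partial'A$. Any two consecutive blocks contain more than $k$ such ends, so there are at most $2|\partial'A|/k$ borders between blocks. Absorb the intersection of $A$ with each block. This adds at most $|\partial'A|+0.2|\partial'A|$ arcs to $F$ and removes more, so $|F|$ decreases. When no such set remains,
\begin{equation}\label{eq:gates}
\text{every }A\subseteq U\text{ has at most }2|\partial'A|\text{ arcs of }F\text{ inside it.}
\end{equation}

Each part $P$ lies in a segment or in a set $Y$ with $|\partial'Y|\le1.2k$. By~\eqref{eq:gates}, $|\partial P|=O(k)$. In the second case $P$ has width at most $0.6k$. In the first case we intersect $P$ with the sets given by (P2), and get few sets of width at most $0.99k$. In both cases (P1) then splits $P$ into few flat sets and pipes with at most $0.99k$ lanes, which is one of the easy situations. It remains to route the demands held by $U$ and by no part $P$.

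\emph{Moving terminals to gates.} Take a terminal of such a demand in a set $A$. At least half of its flow leaves its part, and so uses an arc of $\partial'A$ or an arc of $F$ inside $A$. By~\eqref{eq:gates}, $A$ contains at most $12\kappa|\partial'A|$ such terminals. By max-flow min-cut, all these terminals have \emph{access paths} to gates or to $\partial U$, with total congestion $O(\kappa)$. Only $O(\kappa k)$ access paths end in $\partial U$, and we route their demands by Lemma~\ref{lem:fewchain}.

\emph{Moving between gates.} Every other demand must now be routed between two gates. Fix a border between segments. If a demand has a gate at this border, or gates on both sides of it, then one of its access paths uses an arc of the border or the border separates its terminals. The first case covers $O(\kappa k)$ demands. So does the second, because the portion of $U$ below the border has $2k$ boundary arcs.

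At each border, distribute the demands that pass it evenly over its gates. Each good lane of a segment now carries $O(\kappa)$ ends. Property (P3) connects the successive gates of every demand with congestion $O(\kappa)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
Among flows in $G[U]$ with the same net flows as $f$ and congestion at most $\rho\sigma$, let $f'$ be an integral minimizer of $\sum_e\max\{0,|f'_e|-\sigma\}$. Minimum-cost flow duality gives vertex potentials $\pi$ such that, for every edge $uv$,
\[
\pi(u)=\pi(v)\ \Rightarrow\ |f'_{uv}|\le\sigma,\qquad\qquad \pi(u)<\pi(v)\ \Rightarrow\ f'_{uv}\ge\sigma .
\]
Here $f'_{uv}$ is the flow from $u$ to $v$. Use the ranks of the potentials as levels.

The total supply of $f'/\sigma$ is few. Every edge crossing a threshold between levels carries at least one unit of $f'/\sigma$ upwards, so few edges cross each threshold. Each level set therefore has few boundary edges. Decompose the level sets by Lemma~\ref{lem:decomp}, and let $\cP$ be the resulting partition. Then $|f'|\le\sigma$ inside its parts.

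We turn $G[U]/\cP$ into a chain. By flow integrality, round $f'/\sigma$ to an integral flow $f''$, rounding each edge value and each net flow up or down. Replace an edge with $f''_e\ne0$ by $|f''_e|$ arcs in the direction of the flow. Replace an edge with $f''_e=0$, which must lie within a level, by two opposite arcs. Add dangling arcs to balance the net flows, and subdivide arcs that skip levels.

The result is a chain in which each edge of $G[U]/\cP$ has between $1$ and $\rho$ copies. The separated demands have fractional congestion $O(D)$ in it. Lemma~\ref{lem:chain} therefore routes them in $G[U]/\cP$ with congestion $\lesssim\rho\log w\lesssim\log w$. Lemma~\ref{lem:lift} completes the refinement.
\end{proof}

\section{Running time analysis}

Every phase splits a part, so there are fewer than $n$ phases. Each recursion builds a laminar family, whose size is polynomial. Each local improvement lowers a count of exposed edges, or packs new edges, and so can occur only polynomially often. The individual steps are linear programs, flow computations, and calls to the algorithms of Section~2.2.

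The outcome of each randomized step can be checked, and we repeat the step if it fails. The weaker theorem that supplies $\Psi$ in the second application uses only Fact~\ref{f:round} for its own small instances. The expected running time is therefore polynomial.

\section{Routing on capacitated graphs}\label{sec:cap}

We reduce Theorem~\ref{thm:main} to the setting of Section~2. Let the capacities be $c_e\ge1$, and assume $\kappa\ge1$. Merge parallel edges, so that there are $m\le n^2$ edges, and treat connected components separately.

\paragraph*{Unit capacities} A basic solution of the path formulation splits at most $m$ demands. The unsplit demands already have paths, with congestion at most $\kappa$. So we may assume that there are $k\le m$ demands. Replace each edge $e$ by $\min\{k,\lceil\kappa c_e\rceil\}$ unit edges. The fractional congestion is now at most $1$, and congestion $\mu$ in the new graph gives congestion at most $2\kappa\mu$ in the old one.

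\paragraph*{Bounded degree} A vertex of degree $d$ now carries at most $d$ terminals. Replace it by a $2d\times2d$ grid, and attach its edges and terminals to distinct vertices of the first row. Sending the flow through a uniformly random row keeps the fractional congestion at most $1$. The new graph has maximum degree $4$ and $n^{O(1)}$ vertices. Contracting the grids maps its routings back without increasing any load.

\paragraph*{Approximation} With arbitrary positive capacities, the optimal integral congestion $\mathrm{OPT}$ equals $j/c_e$ for some edge $e$ and some integer $j$ no larger than the number of demands. We try all these values. For the correct one, delete the edges with $c_e\cdot\mathrm{OPT}<1$, which the optimum cannot use, and multiply the other capacities by $\mathrm{OPT}$. Theorem~\ref{thm:main} then applies with $\kappa\le1$ and gives a $\log\log n\cdot(\log\log\log n)^{O(1)}$-approximation.

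\end{document}
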